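\documentclass[11pt]{article}
\usepackage[text={6.5in,8.4in},centering]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\cC{\mathcal{C}}
\def\cX{\mathcal{X}}
\def\cD{\mathcal{D}}
\def\cV{\mathcal{V}}
\def\om{\omega}
\def\eps{\varepsilon}

\begin{document}

\title{Singularity of Gaussian measures of general Hurst parameter under the two-dimensional Euler flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the Euler equation on the two-dimensional torus when the initial vorticity is a Gaussian field with a power law spectrum and Hurst parameter $H$. Higher order quadratic variations are used to recover the deformation of the fluid from the vorticity at a single time. The laws of the vorticity at any two distinct times are proved to be mutually singular for every $H>0$, which is the whole range in which the vorticity is bounded. Thus the question of the quasi-invariance of these Gaussian measures has a negative answer. At each nonzero time the law is singular even with respect to every measure with independent Fourier coefficients. When $H\in(0,1)$, the constant in the sharp modulus of continuity of the vorticity is shown to be almost surely unbounded in time. This is an almost sure form, for these data, of Yudovich's conjecture on the loss of smoothness.
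\end{abstract}

\section{Introduction}

Consider the incompressible Euler equation on the torus $\TT^2=\RR^2/2\pi\ZZ^2$, written for the vorticity,
\begin{equation}\label{euler}
\partial_t\om_t+u_t\cdot\nabla\om_t=0,\qquad u_t=\nabla^\perp\Delta^{-1}\om_t,
\end{equation}
with the random initial condition
\begin{equation}\label{data}
\om_0(x)=\sum_{\ell\in\ZZ^2\setminus\{0\}}a_\ell\, g_\ell\, e^{i\ell\cdot x},
\qquad a_{-\ell}=a_\ell>0,\qquad \lim_{|\ell|\to\infty}|\ell|^{1+H}a_\ell=1.
\end{equation}
The $g_\ell$ are standard complex Gaussian variables, independent except for the relation $g_{-\ell}=\overline{g_\ell}$. The field $\om_0$ is a periodic analogue of a fractional Brownian field with Hurst parameter $H$, and its paths are of class $C^\alpha$ for all $\alpha<H$. We allow any $H>0$. For $H\le0$ the series does not define a function, so $H>0$ is exactly the range in which the classical theory provides a unique global solution. Denote by $\mu$ the law of $\om_0$ and by $\mu_t$ the law of $\om_t$.

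We address two questions. Is $\mu$ \emph{quasi-invariant}, that is, is $\mu_t$ equivalent to $\mu$? And does a typical solution lose smoothness as $t\to\infty$? The closest earlier results are the following.

\begin{description}
\item[(i)] Quasi-invariance is a common property of Hamiltonian partial differential equations. Starting with Tzvetkov \cite{tz}, it has been proved for Gaussian measures with power law spectra under many dispersive flows, including the energy critical Schr\"odinger equation in dimension three \cite{st}. Oh, Sosoe and Tzvetkov \cite{ost} showed that it fails for $i\partial_tu=|u|^2u$. Coe and Tolomeo \cite{ct} found that for the cubic Szeg\H{o} equation it holds at high regularity and can fail at low regularity.

\item[(ii)] For the Euler equation, white noise, which corresponds to $H=-1$, is invariant in a weak sense (see \cite{ac,fl}). Bedrossian and Latocca \cite{bl} proved that a generic Gaussian measure with independent Fourier coefficients, supported on a Sobolev space of order greater than $3$, is not invariant. Non-invariance does not decide whether $\mu_t$ is equivalent to $\mu$. To our knowledge, that question has remained open.

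\item[(iii)] Yudovich conjectured that generic solutions of \eqref{euler} lose smoothness in infinite time (see \cite{yu} and the survey \cite{de}). Growth is known for data with special symmetries, as in \cite{ks}, and near stable steady states \cite{na,dej}. Alazard and Said \cite{as} obtained it for a set of smooth data that is generic in the sense of Baire. Such a set may have measure zero, and we know of no result that holds with probability one for the data \eqref{data}.
\end{description}

The main objective of this paper is to answer the first question for every $H>0$. In Section \ref{s.sing} we construct a set of full $\mu$-measure that every solution leaves at once and never visits again. Hence $\mu_t$ and $\mu_s$ are mutually singular whenever $t\ne s$. No change of density repairs this, since every quasi-invariant $\sigma$-finite measure is singular with respect to $\mu$. We also prove that, for $t\neq0$, the law $\mu_t$ is singular with respect to every probability measure with independent Fourier coefficients, Gaussian or not.

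The method comes from the estimation of volatility. Hu, Nualart and Zhou \cite{hnz}, extending \cite{cnw}, recover $\int|\sigma_s|^pds$ from the power variations of $\int\sigma_sdB^H_s$. They freeze $\sigma$ path by path, so that it may depend on the whole fractional Brownian motion $B^H$, and they use differences of higher order to cover every $H\in(0,1)$. Here the vorticity is $\om_t=\om_0\circ Y_t$, where $Y_t$ is the inverse of the flow of $u$, and the Jacobian matrix $DY_t$ plays the role of the volatility. The map $Y_t$ depends on all of $\om_0$, but it has one more derivative than $\om_0$, and this allows us to freeze it. We show in Section \ref{s.qv} that, for differences $\Delta^k$ of order $k\ge H+2$, almost surely,
\[
\lim_{n\to\infty}n^{2H}\int_{\TT^2}\rho(x)\,\big|\Delta^k_{e/n}\om_t(x)\big|^2dx
=c_{k,H}\int_{\TT^2}\rho(x)\,|DY_t(x)e|^{2H}dx
\]
for all times $t$, vectors $e$ and continuous functions $\rho$. Higher order quadratic variations go back at least to \cite{il}, and quadratic variations were used in \cite{gp,anc} to identify a \emph{deterministic} deformation of a Gaussian field. To conclude, we must know that the flow never returns to a rigid motion. For this we adapt the idea of Shnirelman \cite{sh} that the roughness of the vorticity accumulates monotonically in the flow map.

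The second objective is the long time behavior. In Section \ref{s.growth} we take $H\in(0,1)$, so that $\om_t$ has the modulus of continuity $h^H\sqrt{\log(1/h)}$ at every time, and we prove that the constant in this modulus is almost surely unbounded as $t\to\infty$. No symmetry or closeness to a steady state is assumed. As in \cite{na,dej}, the growth is derived from twisting. The new point is that the twisting is produced by small concentrated vortices, which a Gaussian field contains almost surely. We do not obtain growth when $H\ge1$.

Section \ref{s.prel} contains the background material, and five technical lemmas are proved in the Appendix. The letters $C$ and $c$ stand for positive constants whose values can change from one line to the next.

\section{Preliminaries}\label{s.prel}

This section collects the facts that we need about the Euler flow and Gaussian measures, and fixes the notation for differences.

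Functions on $\TT^2$ are identified with periodic functions on $\RR^2$. For $x\in\TT^2$, $|x|$ is the distance to the origin. Let $J$ be the rotation by $\pi/2$, and set $\nabla^\perp=J\nabla$ and $v\times v'=Jv\cdot v'$. Matrices carry the operator norm. If $F$ is a $2\times2$ matrix with $\det F=1$, then
\begin{equation}\label{sl2}
\|F^{-1}\|=\|F\|,\qquad F^{-1}J=JF^T,\qquad Fv\times Fv'=v\times v'.
\end{equation}
We write $C^\alpha$ for the H\"older space of non-integer order $\alpha>0$. Let $\cC$ be the Banach space of continuous functions on $\TT^2$ with mean zero, and let $\cX$ be the Borel subset of those that belong to $C^\alpha$ for every $\alpha<H$. By Kolmogorov's criterion, $\mu(\cX)=1$.

The velocity is $u_t=K*\om_t$. The kernel $K$ is odd and smooth away from the origin, and $K(z)-Jz/(2\pi|z|^2)$ is smooth near the origin. In particular $|D^jK(z)|\le C|z|^{-1-j}$ for $j=0,1,2$, and Schauder's estimate gives $\|K*f\|_{C^{\alpha+1}}\le C\|f\|_{C^\alpha}$. The next result is classical (see \cite{ch,mp}).

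\begin{thm}\label{wp}
Equation \eqref{euler} defines a group $\{\Phi_t,t\in\RR\}$ of Borel bijections of $\cC$ that commute with translations. Let $\om_0\in\cC\cap C^\alpha$, with $\alpha>0$ not an integer, and put $\om_t=\Phi_t\om_0$. The flow defined by $\partial_tX_t=u_t\circ X_t$, $X_0={\rm id}$, consists of area preserving diffeomorphisms of $\RR^2$, and
\[
\om_t=\om_0\circ Y_t,\qquad Y_t=X_t^{-1}.
\]
The maps $X_t-{\rm id}$ and $Y_t-{\rm id}$ are periodic. On bounded time intervals, these maps and $u_t$ are bounded in $C^{\alpha+1}$, and $\om_t$ is bounded in $C^\alpha$.
\end{thm}

For $H\in(0,1)$ we measure the modulus of continuity of a function $f$ by
\begin{equation}\label{levy}
\Lambda(f)=\limsup_{h\downarrow0}\ \sup_{|x-y|\le h}\frac{|f(x)-f(y)|}{h^H\sqrt{\log(1/h)}}.
\end{equation}
We shall use the following standard facts (see \cite{bo,lt}).

\begin{description}
\item[(G1)] \emph{Concentration.} If $N$ is a function of a standard Gaussian sequence and is $\lambda$-Lipschitz for the $\ell^2$ distance, then ${\rm Var}(N)\le\lambda^2$ and $P(|N-\EE N|>x)\le2e^{-x^2/(2\lambda^2)}$.

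\item[(G2)] \emph{Sudakov's inequality.} If $(\xi_1,\dots,\xi_N)$ is a centered Gaussian vector with $\EE(\xi_i-\xi_j)^2\ge c_0$ for $i\ne j$, then $\EE\max_i\xi_i\ge c\sqrt{c_0\log N}$, where $c$ is universal.

\item[(G3)] \emph{Dudley's bound.} If $H<1$, then $\EE|\om_0(x)-\om_0(y)|^2\le C|x-y|^{2H}$. Consequently $\Lambda(\om_0)<\infty$ almost surely, and $\EE\sup_{|x|\le R}|\om_0(x)-\om_0(0)|\le CR^H$ for all $R>0$.

\item[(G4)] \emph{Cameron--Martin shifts.} If $B\subset\cC$ is a symmetric Borel set and $f\in\cC$ has Fourier coefficients $\hat f_\ell$, then $\mu(B+f)\ge\mu(B)\exp\big(-\frac12\sum_\ell a_\ell^{-2}|\hat f_\ell|^2\big)$.

\item[(G5)] \emph{Zero-one law.} Let $\nu$ be a probability measure on $\cC$ with independent Fourier coefficients, meaning that the pairs $(\hat f_\ell,\hat f_{-\ell})$ are independent. A Borel function on $\cC$ that is unchanged by adding trigonometric polynomials is $\nu$-almost surely constant.
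\end{description}

Throughout the paper we fix an integer $k\ge H+2$. We also fix a non-integer $\alpha\in(0,H)$ so close to $H$ that
\begin{equation}\label{delta}
\delta:=\alpha+\gamma^2-H>0,\qquad\text{where }\gamma=\min(\alpha,1).
\end{equation}
Let $\cD$ be the class of area preserving diffeomorphisms $Y$ of $\RR^2$ such that $Y-{\rm id}$ is periodic and of class $C^{\alpha+1}$. If $\om_0\in\cX$, then $X_t,Y_t\in\cD$ for all $t$.

The difference of order $k$ with step $v\in\RR^2$ is
\[
\Delta^k_vf(x)=\sum_{j=0}^k(-1)^{k-j}\binom kjf(x+jv).
\]
More generally, a \emph{filter} is a finite signed measure $m$ on $\RR^2$ such that $|m|$ has moments of all orders and $\int p\,dm=0$ for every polynomial $p$ of degree less than $k$. We write
\[
\langle f,m\rangle_{x,h}=\int_{\RR^2}f(x+hz)\,m(dz).
\]
Thus $\Delta^k_{he}f(x)=\langle f,m\rangle_{x,h}$ for a filter $m$ supported on $\{0,e,\dots,ke\}$. Let $\mathcal S_0$ be the space of real Schwartz functions whose Fourier transform is supported in $\{1\le|\xi|\le2\}$. Every element of $\mathcal S_0$ is the density of a filter, which we denote by the same letter.

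\section{Quadratic variation of a deformed field}\label{s.qv}

The aim of this section is a limit theorem for the higher order quadratic variations of $\om_0\circ Y$. It must hold for all $Y\in\cD$ on a single event of probability one, so that $Y$ is allowed to depend on $\om_0$. For $e\in\RR^2$ and $\rho\in C(\TT^2)$, define
\[
V_n(f;e,\rho)=n^{2H}\int_{\TT^2}\rho(x)\,\big|\Delta^k_{e/n}f(x)\big|^2dx,
\qquad
c_{k,H}=\int_{\RR^2}\frac{|e^{i\xi_1}-1|^{2k}}{|\xi|^{2+2H}}\,d\xi\in(0,\infty).
\]

We begin with the field $\om_0$ itself. Let $\mathcal Q_n$ be the partition of $\TT^2$ into equal squares of side $2\pi/\lceil\sqrt n\rceil$, and set
\[
N_n(f;Q,v)=\Big(\frac{n^{2H}}{|Q|}\int_Q\big|\Delta^k_{v/n}f(y)\big|^2dy\Big)^{1/2}.
\]
Denote by $E_1$ the Borel set of all $f\in\cX$ such that, for every integer $R\geq1$,
\begin{equation}\label{E1}
\lim_{n\to\infty}\ \max_{Q\in\mathcal Q_n}\ \max_{v\in n^{-1}\ZZ^2,\ |v|\le R}\Big|N_n(f;Q,v)-c_{k,H}^{1/2}|v|^H\Big|=0.
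\end{equation}

\begin{pro}\label{lln}
For every $H>0$ we have $\mu(E_1)=1$.
\end{pro}

\begin{proof}
Fix $R$, let $|v|\le R$, and write $N=N_n(\om_0;Q,v)$. By stationarity,
\[
\EE N^2=\frac1{n^2}\sum_{\ell\neq0}\big(|\ell|^{1+H}a_\ell\big)^2\,\frac{|e^{iv\cdot\ell/n}-1|^{2k}}{|\ell/n|^{2+2H}}.
\]
The terms of this Riemann sum are bounded by $C\min(|\xi|^{2k},1)|\xi|^{-2-2H}$ at $\xi=\ell/n$. Hence $\EE N^2\to c_{k,H}|v|^{2H}$, uniformly in $Q$ and $|v|\le R$.

Next, $N$ is a seminorm of the sequence $(g_\ell)$. Bounding the integral over $Q$ by the integral over $\TT^2$ and using Parseval's identity, we see that its Lipschitz constant is at most
\[
C|Q|^{-1/2}\sup_\ell n^Ha_\ell\,|e^{iv\cdot\ell/n}-1|^k
\le Cn^{1/2}\,n^{-1}\sup_{s>0}s^{-1-H}\min(s,1)^k\le Cn^{-1/2}.
\]
The last supremum is finite because $k\ge H+1$. By (G1), $0\le\EE N^2-(\EE N)^2\le C/n$ and $P(|N-\EE N|>\eps)\le2e^{-c\eps^2n}$. There are only $O(n^3)$ pairs $(Q,v)$ in \eqref{E1}, so the Borel--Cantelli lemma completes the proof.
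\end{proof}

The passage to deformed fields is deterministic.

\begin{thm}\label{qv}
Let $H>0$ and $f\in E_1$. Then for all $Y\in\cD$, $e\in\RR^2$ and $\rho\in C(\TT^2)$,
\begin{equation}\label{qv.lim}
\lim_{n\to\infty}V_n(f\circ Y;e,\rho)=c_{k,H}\int_{\TT^2}\rho(x)\,|DY(x)e|^{2H}dx.
\end{equation}
\end{thm}

\begin{proof}
By linearity we may assume $\rho\ge0$. Then $V_n^{1/2}$ is a weighted $L^2$ norm of $n^H\Delta^k_{e/n}(f\circ Y)$, and we may modify this function by any term that tends to zero uniformly. Put $X=Y^{-1}$, $\tilde\rho=\rho\circ X$ and $v(y)=DY(X(y))e$. The function $v$ is periodic and $\gamma$-H\"older continuous.

\medskip\noindent{\bf Step 1:} We replace $Y$ by its tangent map. By Lemma \ref{freeze}(i), uniformly in $x$,
\[
n^H\Delta^k_{e/n}(f\circ Y)(x)=n^H\big(\Delta^k_{DY(x)e/n}f\big)(Y(x))+O(n^{-\delta}).
\]
Since $Y$ preserves area, the change of variables $y=Y(x)$ reduces the problem to the limit of
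\[
\int_{\TT^2}\tilde\rho(y)\,\big|n^H\Delta^k_{v(y)/n}f(y)\big|^2dy.
\]

\noindent{\bf Step 2:} We make the step constant on each square. For $Q\in\mathcal Q_n$, choose $y_Q\in Q$ and a point $v_Q\in n^{-1}\ZZ^2$ nearest to $v(y_Q)$. Then $|v(y)-v_Q|\le Cn^{-\gamma/2}$ on $Q$. By Lemma \ref{step} with $\eps=\gamma^2/4$,
\[
\max_{Q}\,\sup_{y\in Q}\ n^H\big|\Delta^k_{v(y)/n}f(y)-\Delta^k_{v_Q/n}f(y)\big|\le Cn^{-\gamma^2/4}.
\]

\noindent{\bf Step 3:} The numbers $N_n(f;Q,v_Q)$ are bounded by \eqref{E1}, and $\tilde\rho$ is uniformly continuous. Therefore
\[
\sum_Q\int_Q\tilde\rho(y)\big|n^H\Delta^k_{v_Q/n}f(y)\big|^2dy
=\sum_Q|Q|\,\tilde\rho(y_Q)\,N_n(f;Q,v_Q)^2+o(1).
\]
By \eqref{E1} again, this converges to $c_{k,H}\int\tilde\rho\,|v|^{2H}dy$, which is the right-hand side of \eqref{qv.lim}.
\end{proof}

\begin{rem}\label{cg}
Let $e_1,e_2$ be the standard basis. The limits \eqref{qv.lim} for $e\in\{e_1,e_2,e_1+e_2\}$ and for $\rho$ in a family with dense linear span determine the Cauchy--Green tensor $DY^TDY$ at every point.
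\end{rem}

\section{Singularity of the transported measures}\label{s.sing}

By Theorem \ref{qv}, the vorticity $\om_t$ records the Cauchy--Green tensor of $Y_t$. We now show that this tensor is not constant when $t\ne0$, and we derive the main theorem.

Fix a nonzero function $\varphi\in\mathcal S_0$ and define
\[
E_2=\Big\{f\in\cX:\ \sup_{n\ge1}n^{H+\delta}\big|\langle f,\varphi\rangle_{0,1/n}\big|=\infty\Big\}.
\]
The random variable $n^H\langle\om_0,\varphi\rangle_{0,1/n}$ is Gaussian. Its variance $n^{2H}\sum_\ell a_\ell^2|\hat\varphi(\ell/n)|^2$ converges to $\int|\xi|^{-2-2H}|\hat\varphi(\xi)|^2d\xi>0$. Hence $P(n^{H+\delta}|\langle\om_0,\varphi\rangle_{0,1/n}|\le M)\to0$ for every $M$, and $\mu(E_2)=1$.

The next proposition is a pointwise version of the argument of Shnirelman \cite{sh}.

\begin{pro}\label{noreturn}
If $\om_0\in E_2$ and $T\ne0$, then the map $X_T$ is not affine.
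\end{pro}

\begin{proof}
Put $F_t=DX_t(0)$ and $A_t(y)=X_t(0)+F_ty$. Then $\det F_t=1$ and
\begin{equation}\label{Finv}
\frac d{dt}F_t^{-1}=-F_t^{-1}Du_t(X_t(0)).
\end{equation}
For a function $\chi\in\mathcal S_0$, to be chosen later, and for $h\in(0,1]$, define
\[
Z_h(t)=\int_{\RR^2}F_t^{-1}X_t(hz)\cdot\nabla^\perp\chi(z)\,dz.
\]
This integral vanishes whenever $X_t$ is affine. All error terms below are uniform for $t$ between $0$ and $T$.

\medskip\noindent{\bf Step 1:} We compute the derivative of $Z_h$. By \eqref{Finv},
\[
Z_h'(t)=\int F_t^{-1}\big[u_t(X_t(hz))-Du_t(X_t(0))X_t(hz)\big]\cdot\nabla^\perp\chi(z)\,dz.
\]
Apply Lemma \ref{freeze}(ii) to the components of $u_t$, with $Y=X_t$ and the filters $\partial_1\chi$, $\partial_2\chi$. This gives
\[
Z_h'(t)=\int F_t^{-1}u_t(A_t(hz))\cdot\nabla^\perp\chi(z)\,dz+O(h^{H+1+\delta}).
\]
Let $\Psi_t=(\Delta^{-1}\om_t)\circ A_t$, and let $\mathcal L_t$ be the constant coefficient operator ${\rm div}(F_t^{-1}F_t^{-T}\nabla)$. By \eqref{sl2} and the chain rule,
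\[
F_t^{-1}u_t\circ A_t=\nabla^\perp\Psi_t,\qquad \mathcal L_t\Psi_t=\om_t\circ A_t.
\]
Define $\varphi_t\in\mathcal S_0$ by $\hat\varphi_t(\xi)=|\xi|^2|F_t^{-T}\xi|^{-2}\hat\chi(\xi)$, so that $\mathcal L_t\varphi_t=\Delta\chi$. Integrating by parts, we obtain
\[
\int(\nabla^\perp\Psi_t)(hz)\cdot\nabla^\perp\chi(z)\,dz
=-\frac1h\int\Psi_t(hz)\,\mathcal L_t\varphi_t(z)\,dz
=-h\,\langle\om_t\circ A_t,\varphi_t\rangle_{0,h}.
\]
The functions $\varphi_t$ form a bounded set in the Schwartz space. By Lemma \ref{freeze}(i), we may replace $\om_t\circ A_t$ in the last bracket by $\om_t\circ X_t=\om_0$, with an error $O(h^{H+\delta})$. Thus
\begin{equation}\label{Zprime}
Z_h'(t)=-h\,\langle\om_0,\varphi_t\rangle_{0,h}+O(h^{H+1+\delta}).
\end{equation}

\noindent{\bf Step 2:} We choose $\chi$. The function
\[
q(\xi)=\int_0^T\frac{|\xi|^2}{|F_t^{-T}\xi|^2}\,dt
\]
is smooth, even and nowhere zero on $\RR^2\setminus\{0\}$. So $\hat\chi=\hat\varphi/q$ defines an element of $\mathcal S_0$, and for this choice $\int_0^T\varphi_t\,dt=\varphi$. Integrating \eqref{Zprime} and using $Z_h(0)=0$, we get
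\[
Z_h(T)=-h\,\langle\om_0,\varphi\rangle_{0,h}+O(h^{H+1+\delta}).
\]
If $X_T$ were affine, we would have $\langle\om_0,\varphi\rangle_{0,h}=O(h^{H+\delta})$, contrary to $\om_0\in E_2$.
\end{proof}

\begin{thm}\label{main}
Let $H>0$ and $E=E_1\cap E_2$. Then $\mu(E)=1$, and the following statements hold.
\begin{enumerate}
\item[(i)] The Borel sets $\Phi_t(E)$, $t\in\RR$, are pairwise disjoint. In particular, $\mu_t$ and $\mu_s$ are mutually singular whenever $t\ne s$.
\item[(ii)] If a $\sigma$-finite measure $\nu$ on $\cC$ is equivalent to its image under every $\Phi_t$, then $\nu$ and $\mu$ are mutually singular.
\item[(iii)] If $t\ne0$, then $\mu_t$ is singular with respect to every probability measure on $\cC$ with independent Fourier coefficients.
\end{enumerate}
\end{thm}

\begin{proof}
We have already seen that $\mu(E_1)=\mu(E_2)=1$. For $f\in\cX$, let $G_t(f)=DY_t^TDY_t$, where $Y_t$ is the inverse flow of the solution that starts from $f$.

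\medskip\noindent{\bf Step 1:} We claim that $G_t(f)$ is not constant if $f\in E$ and $t\ne0$. Suppose that it equals a constant matrix $G$. Then $Y_t\circ G^{-1/2}$ is a diffeomorphism of $\RR^2$ whose Jacobian matrix is orthogonal everywhere. This map and its inverse are $1$-Lipschitz, so it is an isometry and hence affine. Then $X_t$ is affine, contrary to Proposition \ref{noreturn}.

\medskip\noindent{\bf Step 2:} We prove (i) and (ii). Suppose that $f\in E$ and $\Phi_tf\in E$ for some $t\ne0$. We compute the limit of $V_n(\Phi_tf;e,\rho)$ from Theorem \ref{qv} in two ways, once for the pair $(f,Y_t)$ and once for the pair $(\Phi_tf,{\rm id})$. By Remark \ref{cg}, $G_t(f)$ is the identity matrix, which contradicts Step 1. Hence $\Phi_t(E)\cap E=\emptyset$ for $t\ne0$. The group property and the equality $\mu_t(\Phi_t(E))=1$ now give (i).

If $\nu$ is as in (ii) and $\nu(E)>0$, then the sets $\Phi_t(E)$ form an uncountable disjoint family of sets of positive measure. This is impossible for a $\sigma$-finite measure, so $\nu(E)=0$.

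\medskip\noindent{\bf Step 3:} We prove (iii). Take nonnegative functions $\rho_1,\rho_2,\dots$ whose span is dense in $C(\TT^2)$. For $f\in\cC$, let $\cV(f)$ be the countable family of numbers
\[
\limsup_{n\to\infty}V_n(f;e,\rho_j)\in[0,\infty],\qquad e\in\{e_1,e_2,e_1+e_2\},\quad j\ge1.
\]
Adding a trigonometric polynomial to $f$ changes $V_n^{1/2}$ by $O(n^{H-k})$, so it does not change $\cV(f)$. If $\nu$ has independent Fourier coefficients, (G5) shows that $\cV$ is $\nu$-almost surely equal to a constant $\mathbf v$. It suffices to prove that $\mu_t(\cV=\mathbf v)=0$.

Assume the contrary. For $f\in E$, the values $\cV(\Phi_tf)$ and $G_t(f)$ determine each other, by Theorem \ref{qv} and Remark \ref{cg}. So there is a continuous matrix field $G$ on $\TT^2$ such that $G_t(\om_0)=G$ with positive probability. By Step 1, $G$ is not constant. The measure $\mu$ is translation invariant and $\Phi_t$ commutes with translations, so every translate of $G$ has the same positive probability. But a nonconstant continuous function on the connected space $\TT^2$ takes infinitely many values, and hence has infinitely many distinct translates. This is a contradiction.
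\end{proof}

\begin{rem}
Theorem \ref{main} holds however large $H$ is, in contrast with the results for the Szeg\H{o} equation in \cite{ct}. Differences of high order are what make this possible. For $H>1$, first order differences would only measure $\nabla\om_t$, which cannot separate the smooth part of the field from its rough part.
\end{rem}

\section{Growth of the modulus of continuity}\label{s.growth}

In this section $H\in(0,1)$. Recall the quantity $\Lambda$ defined in \eqref{levy}.

\begin{thm}\label{growth}
Let $H\in(0,1)$. There is a constant $c_*>0$ such that, almost surely,
\begin{equation}\label{two}
c_*\|DX_t\|_\infty^H\le\Lambda(\om_t)\le\Lambda(\om_0)\,\|DX_t\|_\infty^H<\infty\qquad\text{for all }t\in\RR,
\end{equation}
and
\[
\limsup_{t\to\infty}\|DX_t\|_\infty=\limsup_{t\to\infty}\Lambda(\om_t)=\infty.
\]
\end{thm}

The proof rests on a deterministic criterion for the growth of $DX_t$. Fix $0<\beta_1<H<\beta_2<1$ and put $w(s)=s^{\beta_1}+s^{\beta_2}$. Fix also a smooth function $b\ge0$, supported in the unit disc, with $\int b=1$. For $\eps\le1/2$, set $b_\eps(x)=\eps^{-2}b((x-e_1)/\eps)$. We say that $f$ has an \emph{$\eps$-vortex at scale $r\le1$ with background $M$} if
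\begin{equation}\label{vortex}
\big|f(x)-f(0)-r^Hb_\eps(x/r)\big|\le Mr^Hw(|x|/r)\qquad\text{for all }x\in[-\pi,\pi]^2.
\end{equation}

\begin{pro}\label{twist}
Given $M,L\ge1$, there exist $\eps_0,r_0>0$ with the following property. If $\om_0\in\cX$ has an $\eps$-vortex at scale $r$ with background $M$, for some $\eps\le\eps_0$ and $r\le r_0$, then $\sup_{t\ge0}\|DX_t\|_\infty>L$.
\end{pro}

\begin{proof}
Suppose that $\|DX_t\|_\infty\le L$ for all $t\ge0$. By \eqref{sl2}, $X_t$ and $Y_t$ are $L$-Lipschitz, both on $\RR^2$ and on $\TT^2$. We observe the fluid in the frame carried by the particle that starts at the origin. Set
\[
F_t=DX_t(0),\qquad z_t(x)=X_t(x)-X_t(0),\qquad\zeta_t(x)=F_t^{-1}z_t(x).
\]
Then $\zeta_0={\rm id}$, and $\zeta_t$ and its inverse are $L^2$-Lipschitz. By \eqref{Finv},
\begin{equation}\label{zeta}
\partial_t\zeta_t(x)=F_t^{-1}R_t(z_t(x)),\qquad
R_t(z)=u_t(X_t(0)+z)-u_t(X_t(0))-Du_t(X_t(0))z.
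\end{equation}
We will find two pairs of particles that turn at different speeds in this frame. In Steps 1 and 2, the constants $C$ and the symbols $O(\cdot)$ do not depend on $t$, $\eps$, $r$ or the parameter $\lambda$ introduced below. They may depend on $M$ and $L$.

\medskip\noindent{\bf Step 1:} We isolate the velocity induced by the vortex. Put
\[
\kappa(z,y)=K(z-y)-K(-y)-DK(-y)z.
\]
Since $K$ is odd, we may subtract the constant $\om_0(0)=\om_t(X_t(0))$ from the vorticity in the Biot--Savart law. The resulting function is H\"older continuous and vanishes at $X_t(0)$, so we may differentiate under the integral at this point. Changing to Lagrangian variables, we obtain
\[
R_t(z)=\int_{\TT^2}\kappa(z,z_t(y))\,\big(\om_0(y)-\om_0(0)\big)\,dy.
\]
Let $p(dy)=r^{-2}b_\eps(y/r)\,dy$. This is a probability measure on the disc of radius $\eps r$ around $x_1=re_1$. On the torus we have $w(|y|/r)\le Lw(|z_t(y)|/r)$, and $z_t$ preserves area. Hence \eqref{vortex} and Lemma \ref{far} give, when $4Lr\le1$ and $|z|\le2Lr$,
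\begin{equation}\label{Rsplit}
R_t(z)=r^{2+H}\int\kappa(z,z_t(y))\,p(dy)+O(r^{1+H}).
\end{equation}

\noindent{\bf Step 2:} We show that a particle close to the vortex turns around it. Let $x_2=(1+\lambda)re_1$, where $\lambda\le1/2$ will be chosen small, and assume $\eps\le\lambda/(4L^2)$. As is usual for concentrated vortices (see \cite{mp}), we measure positions from the center of vorticity:
\[
D_t=z_t(x_2)-\int z_t(x)\,p(dx),\qquad d_t=F_t^{-1}D_t.
\]
For every $y$ with $|y-x_1|\le\eps r$ we have
\begin{equation}\label{Dt}
\big|z_t(x_2)-z_t(y)-D_t\big|\le2L\eps r\le\frac{\lambda r}{2L}.
\end{equation}
Taking $y=x_1$, we find $\lambda r/(2L)\le|D_t|\le2L\lambda r$. By \eqref{zeta} and \eqref{Rsplit},
\begin{align*}
F_td_t'={}&r^{2+H}\int K(z_t(x_2)-z_t(y))\,p(dy)-r^{2+H}\iint K(z_t(x)-z_t(y))\,p(dx)p(dy)\\
&-r^{2+H}\int DK(-z_t(y))D_t\,p(dy)+O(r^{1+H}).
\end{align*}
The double integral converges absolutely, and it vanishes because $K$ is odd. The third term is $O(r^H|D_t|)=O(\lambda r^{1+H})$, because $|z_t(y)|\ge r/(2L)$ on the support of $p$. For the first term we use \eqref{Dt} and the expansion of $K$ at the origin. If $\eps/\lambda$ and $r$ are small enough, then on the support of $p$
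\[
D_t\times K(z_t(x_2)-z_t(y))=\frac1{2\pi}+O(\eps/\lambda)+O(r).
\]
Combining these estimates with \eqref{sl2}, we get
\[
d_t\times d_t'=D_t\times F_td_t'\ge r^{2+H}\Big(\frac1{2\pi}-C\lambda-C\frac\eps\lambda-Cr\Big).
\]
We fix $\lambda$ first, and then $\eps_0$ and $r_0$, so that the last factor is at least $1/10$. Since $|d_t|\le2L^2\lambda r$, the angular velocity of $d_t$ satisfies
\begin{equation}\label{fast}
\frac{d_t\times d_t'}{|d_t|^2}\ge\Omega:=\frac{r^H}{40L^4\lambda^2}\qquad\text{for all }t\ge0.
\end{equation}
By \eqref{Dt} with $y=x_1$, the segment from $D_t$ to $z_t(x_2)-z_t(x_1)$ avoids the origin. So $d_t$ and $\zeta_t(x_2)-\zeta_t(x_1)$ never point in opposite directions. By \eqref{fast}, the argument of $\zeta_t(x_2)-\zeta_t(x_1)$ increases by at least $\Omega t-2\pi$ during $[0,t]$.

\medskip\noindent{\bf Step 3:} We show that a particle very close to the origin turns more slowly. The functions $\om_t=\om_0\circ Y_t$ are bounded in $C^\alpha$ uniformly in $t\geq0$. By Schauder's estimate, $|R_t(z)|\le C'|z|^{1+\alpha}$ with $C'$ independent of $t$. For $x_3=se_1$, \eqref{zeta} then gives
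\[
\frac{|\partial_t\zeta_t(x_3)|}{|\zeta_t(x_3)|}\le C'L^{4+\alpha}s^\alpha.
\]
Fix $s>0$ so that this is at most $\Omega/2$. The argument of $\zeta_t(x_3)=\zeta_t(x_3)-\zeta_t(0)$ changes by at most $\Omega t/2$ during $[0,t]$.

\medskip\noindent{\bf Step 4:} We compare the two pairs. For $\tau\in[0,1]$, put $x(\tau)=(1-\tau)x_3+\tau x_2$ and $\tilde x(\tau)=\tau x_1$. The difference $x(\tau)-\tilde x(\tau)$ is a multiple of $e_1$, with coefficient at least $\min(s,\lambda r)$. So $\zeta_t(x(\tau))-\zeta_t(\tilde x(\tau))$ never vanishes, and it has a continuous argument $\vartheta(t,\tau)$ on $[0,\infty)\times[0,1]$ with $\vartheta(0,\tau)=0$. The Lipschitz bounds on $\zeta_t$ and its inverse give
\[
|\partial_\tau\vartheta(t,\tau)|\le L^4\,\frac{|x_2-x_3|+|x_1|}{\min(s,\lambda r)}.
\]
Hence $\vartheta(t,1)-\vartheta(t,0)$ is bounded in $t$. But by Steps 2 and 3 it is at least $\Omega t/2-2\pi$. This contradiction proves the proposition.
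\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
By \eqref{sl2}, $Y_t$ is Lipschitz with constant $\|DX_t\|_\infty$. Together with (G3), this gives the upper bound in \eqref{two}.

For the lower bound, fix a countable base of open discs $B$ and a countable dense set of unit vectors $v$. We work on the event of probability one where Lemma \ref{sud} holds for all of them. Let $t\in\RR$, $y_0\in\RR^2$ and $\eta>0$. The smallest singular value of $DX_t(y_0)$ is $\sigma=1/\|DX_t(y_0)\|$. Since $DX_t$ is continuous, we can choose $B$ and $v$ in our families so that
\[
|X_t(y+hv)-X_t(y)|\le(\sigma+\eta)h\qquad\text{for all }y\in B\text{ and all small }h>0.
\]
Since $\om_t\circ X_t=\om_0$, Lemma \ref{sud} yields $(\sigma+\eta)^H\Lambda(\om_t)\ge c_*$. Letting $\eta\to0$ and taking the supremum over $y_0$ proves \eqref{two}.

Finally, let $M$ be the constant in Lemma \ref{exist}. Almost surely, for every integer $L\geq1$, the field $\om_0$ satisfies the hypothesis of Proposition \ref{twist}. Hence $\sup_{t\ge0}\|DX_t\|_\infty=\infty$. Since $DX_t$ is bounded on bounded time intervals, the theorem follows from \eqref{two}.
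\end{proof}

\begin{rem}
Theorem \ref{growth} says that almost every solution stays in the Banach space of functions with modulus of continuity $h^H\sqrt{\log(1/h)}$, but leaves every bounded subset of it. We obtain no rate of growth, and no growth of the weaker norms $C^\alpha$ with $\alpha<H$. The condition $H<1$ is used in Lemma \ref{far}. For $H\geq1$, the non-affine part of the background velocity need not be negligible compared with the velocity induced by a small vortex.
\end{rem}

\section{Appendix}

We prove here the five lemmas used above. The first one allows us to freeze the Jacobian matrix of a deformation. It is an elementary form of the paralinearization of a composition (compare \cite{bony}).

\begin{lem}\label{freeze}
Let $Y\in\cD$, let $m$ be a filter, and put $A_x(y)=Y(x)+DY(x)(y-x)$. The following estimates hold for all $x\in\RR^2$ and $h\in(0,1]$.
\begin{enumerate}
\item[(i)] If $f\in C^\alpha(\TT^2)$, then $\big|\langle f\circ Y-f\circ A_x,m\rangle_{x,h}\big|\le Ch^{H+\delta}$.
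\item[(ii)] If $f\in C^{\alpha+1}(\TT^2)$, then $\big|\langle f\circ Y-f\circ A_x,m\rangle_{x,h}-Df(Y(x))\langle Y,m\rangle_{x,h}\big|\le Ch^{H+1+\delta}$.
\end{enumerate}
The constant $C$ depends only on $H$, $k$, $\alpha$, and bounds for the norm of $f$, for $\|Y-{\rm id}\|_{C^{\alpha+1}}$ and for finitely many moments of $|m|$.
\end{lem}

\begin{proof}
In this proof $O(h^s)$ denotes a function of $z$ bounded by $Ch^s(1+|z|)^N$ for some $N$. Put $\eta=Y(x+hz)-Y(x)$ and $\eta_0=hDY(x)z$. By Taylor's formula, $\eta$ and $\eta_0$ are $O(h)$, and
\[
\eta-\eta_0=O(h^{1+\gamma}),\qquad\eta=T(hz)+O(h^{\alpha+1}),
\]
where $T$ is a polynomial of degree less than $k$ with $T(0)=0$. In particular,
\begin{equation}\label{Ym}
|\langle Y,m\rangle_{x,h}|\le Ch^{\alpha+1}.
\end{equation}
If $\alpha<1$, then (i) follows from $|f(Y(x)+\eta)-f(Y(x)+\eta_0)|\le C|\eta-\eta_0|^\alpha=O(h^{\alpha+\gamma^2})$ and \eqref{delta}.

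In the remaining cases $f\in C^\beta$, with $\beta\in\{\alpha,\alpha+1\}$ and $\beta>1$. Write $f(Y(x)+y)=P(y)+R(y)$, where $P$ is the Taylor polynomial of degree $[\beta]<k$. Then $|DR(y)|\le C|y|^{\beta-1}$, so
\[
R(\eta)-R(\eta_0)=O(h^{\beta+\gamma}).
\]
The filter annihilates $P(\eta_0)$ and the constant term of $P(\eta)$. The linear term of $P(\eta)$ contributes $Df(Y(x))\langle Y,m\rangle_{x,h}$. A monomial of degree at least two in $\eta$ equals the same monomial in $T(hz)$, up to $O(h^{\alpha+2})$. The latter is a polynomial in $hz$, whose terms of degree less than $k$ are annihilated and whose other terms are $O(h^k)$. Since $\beta+\gamma\le\alpha+2<k$, we conclude that
\[
\big|\langle f\circ Y-f\circ A_x,m\rangle_{x,h}-Df(Y(x))\langle Y,m\rangle_{x,h}\big|\le Ch^{\beta+\gamma}.
\]
For $\beta=\alpha+1$ this proves (ii), because $\alpha+\gamma\ge H+\delta$. For $\beta=\alpha>1$ we have $\alpha+\gamma=\alpha+1=H+\delta$, and (i) follows from \eqref{Ym}.
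\end{proof}

\begin{lem}\label{step}
Let $f\in\cX$ and $R,\eps>0$. There is a constant $C$ such that, for all $n\ge1$ and $|v|,|v'|\le R$,
\[
n^H\big\|\Delta^k_{v/n}f-\Delta^k_{v'/n}f\big\|_\infty\le Cn^\eps|v-v'|^\gamma.
\]
\end{lem}

\begin{proof}
Choose a non-integer $\beta\in[\alpha,H)$ with $H-\beta\le\eps$. If $\beta<1$, a term by term comparison bounds the supremum norm by $Cn^{-\beta}|v-v'|^\beta$. If $\beta>1$, subtract from $f$ its Taylor polynomial of degree $[\beta]$ at the point considered. This does not change the differences. The gradient of the remainder is at most $Cn^{1-\beta}$ within distance $kR/n$ of that point, which gives the bound $Cn^{-\beta}|v-v'|$. Since $\min(\beta,1)\ge\gamma$, the lemma follows.
\end{proof}

In the last three lemmas $H\in(0,1)$, and $w$, $b_\eps$ and $\kappa$ are as in Section \ref{s.growth}.

\begin{lem}\label{far}
If $L\geq1$, $4Lr\le1$ and $|z|\le2Lr$, then
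\[
\int_{\TT^2}|\kappa(z,y)|\,w(|y|/r)\,dy\le Cr,
\]
where $C$ depends only on $L$, $\beta_1$ and $\beta_2$.
\end{lem}

\begin{proof}
For $|y|\le4Lr$ we use $|\kappa(z,y)|\le C(|z-y|^{-1}+|y|^{-1}+r|y|^{-2})$. After the substitution $y=ry'$, the integral over this region is at most $Cr$, because $\beta_1>0$. For $|y|>4Lr\ge2|z|$, Taylor's formula gives $|\kappa(z,y)|\le Cr^2|y|^{-3}$, and $w(|y|/r)\le2(|y|/r)^{\beta_2}$. The integral over this region is also at most $Cr$, because $\beta_2<1$.
\end{proof}

\begin{lem}\label{sud}
There is a constant $c_*>0$ such that, for every open disc $B$ and every unit vector $v$, almost surely,
\[
\limsup_{h\downarrow0}\ \sup_{y\in B}\frac{|\om_0(y+hv)-\om_0(y)|}{h^H\sqrt{\log(1/h)}}\ge c_*.
\]
\end{lem}

\begin{proof}
For small $h$, choose $N\ge h^{-1/2}$ points $y_1,\dots,y_N\in B$ whose mutual distances on the torus are at least $\sqrt h$. Put $\xi_i=h^{-H}(\om_0(y_i+hv)-\om_0(y_i))$. By (G3), these variables have bounded variances.

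Fix a nonzero smooth radial function $\Theta$, supported in $\{1\le|\xi|\le2\}$, with $0\le\Theta(\xi)\le\frac12|\xi|^{-2-2H}$. Set $\Theta_v(\xi)=\Theta(\xi)|e^{i\xi\cdot v}-1|^2$. The number $c_0=\int\Theta_v>0$ does not depend on $v$. For small $h$ we have $a_\ell^2\ge h^{2+2H}\Theta(h\ell)$ for all $\ell\neq0$, and therefore
\[
\EE(\xi_i-\xi_j)^2\ge2h^2\sum_\ell\Theta_v(h\ell)\big(1-\cos(\ell\cdot(y_i-y_j))\big).
\]
By the Poisson summation formula and the rapid decay of $\widehat{\Theta_v}$, the right-hand side converges to $2c_0$, uniformly in $i\ne j$. Hence (G2) gives $\EE\max_i\xi_i\ge2c_*\sqrt{\log(1/h)}$ for small $h$, with $c_*>0$ independent of $B$ and $v$. By (G1), the variance of $\max_i\xi_i$ is bounded. So the event $\{\max_i\xi_i\ge c_*\sqrt{\log(1/h)}\}$ has probability tending to one, and almost surely it occurs for infinitely many $h=1/n$.
\end{proof}

\begin{lem}\label{exist}
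There is a constant $M\geq1$ such that, almost surely, for every $\eps\in\{1/2,1/3,\dots\}$, the field $\om_0$ has an $\eps$-vortex with background $M$ at arbitrarily small scales.
\end{lem}

\begin{proof}
For $r\le1$, consider the seminorm
\[
S_r(f)=\sup_{x\in[-\pi,\pi]^2\setminus\{0\}}\frac{|f(x)-f(0)|}{r^Hw(|x|/r)}.
\]
Splitting the supremum over the annuli $2^{j-1}r<|x|\le2^jr$ and using (G3), we obtain
\[
\EE S_r(\om_0)\le C\sum_{j\in\ZZ}\frac{2^{jH}}{w(2^{j-1})}=:M_0.
\]
The series converges because $\beta_1<H<\beta_2$. Hence $P(S_r(\om_0)\le2M_0)\ge1/2$ for all $r\le1$.

Fix $\eps$, and let $f_r\in\cC$ be the periodization of $r^Hb_\eps(x/r)$ minus its mean. Condition \eqref{vortex} says exactly that $S_r(f-f_r)\le M$. Since $b_\eps$ is smooth and compactly supported,
\[
\sum_{\ell\neq0}a_\ell^{-2}\big|(\widehat{f_r})_\ell\big|^2\le Cr^2\sum_\ell|r\ell|^{2+2H}\big|\widehat{b_\eps}(r\ell)\big|^2\le C_\eps,
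\]
uniformly in $r\le1$. By (G4), $P(S_r(\om_0-f_r)\le2M_0)\ge\frac12e^{-C_\eps/2}$. Consequently
\[
\Xi:=\liminf_{n\to\infty}S_{1/n}(\om_0-f_{1/n})\le2M_0
\]
with positive probability.

A trigonometric polynomial $g$ satisfies $|g(x)-g(0)|\le C|x|^{\beta_2}$, so $S_r(g)\le Cr^{\beta_2-H}\to0$ as $r\to0$. Thus $\Xi$ is unchanged when $g$ is added to $\om_0$, and (G5) shows that $\Xi\le2M_0$ almost surely. Since $M_0$ does not depend on $\eps$, the lemma holds with $M=2M_0+1$.
\end{proof}

\end{document}
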